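\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}
\title{Sharp Logarithmic Bounds for the Wolff Circular Maximal Function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Wolff circular maximal function has $L^3$ operator norm comparable to $(\log 1/\delta)^{2/3}$, and that the same is true when circles are replaced by any $C^3$ family of curves with cinematic curvature. The best previous upper bound was $C_\epsilon\delta^{-\epsilon}$, even for circles. More generally, we determine the $L^p\to L^q$ norm up to constants for all $p$ and $q$. It follows that if a planar set contains a circle of every radius, then its $\delta$--neighborhood has area $\gtrsim(\log 1/\delta)^{-2}$, which is optimal. The proof rests on a signed count of four-cycles of tangencies, which gives a power saving for families of curves that do not concentrate in small balls.
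\end{abstract}

\maketitle

\section{Introduction}
Let $C^\delta(x,r)$ denote the annulus of points within $\delta$ of the circle with center $x$ and radius $r$. Wolff \cite{Wolff1} proved that the maximal function
\[
M^\delta w(r)=\sup_{x\in\RR^2}\frac1{|C^\delta(x,r)|}\int_{C^\delta(x,r)}|w|
\]
obeys the estimate
\begin{equation}\label{wolff}
\norm{M^\delta w}_{L^3([1/2,1])}\leq C_\epsilon\delta^{-\epsilon}\norm{w}_{L^3(\RR^2)},\qquad\epsilon>0.
\end{equation}
Consequently Besicovitch--Rado--Kinney (BRK) sets, that is, compact planar sets containing a circle of each radius in $[1/2,1]$, have dimension 2. Such sets can have area zero, so some loss in \eqref{wolff} is unavoidable.

A variable coefficient version was introduced by Kolasa and Wolff \cite{KW}. Suppose that $\Phi$ is a real function defined near $(a,b)\in\RR^2\times\RR^2$, and that it satisfies the \emph{cinematic curvature} conditions of Sogge \cite{Sogge}:
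\begin{equation}\label{cinematic}
\nabla_y\Phi(a,b)\neq0,\qquad
\det\bigg(\nabla_x\left[\begin{array}{c}e\cdot\nabla_y\Phi\\ e\cdot\nabla_y\big(\frac{e\cdot\nabla_y\Phi}{|\nabla_y\Phi|}\big)\end{array}\right]\bigg)(a,b)\neq0.
\end{equation}
Here $e\perp\nabla_y\Phi(a,b)$ and $|e|=1$. Given small open neighborhoods $U_1\ni a$ and $U_2\ni b$, put $\Gamma(x,r)=\{y\in U_2\colon\Phi(x,y)=r\}$, write $\Gamma^\delta(x,r)$ for its $\delta$--neighborhood, and set
\[
M_\Phi^\delta w(r)=\sup_{x\in U_1}\frac1\delta\int_{\Gamma^\delta(x,r)}|w|.
\]
(We divide by $\delta$ so that curves which barely enter $U_2$ play no role.) Kolasa and Wolff obtained sharp $L^p\to L^q$ bounds when $p<8/3$. Zahl \cite{Zahl1} proved the analogue of \eqref{wolff} for all smooth $\Phi$. Pramanik, Yang and Zahl \cite{PYZ} extended this to $\Phi\in C^3$, and Zahl \cite{Zahl2} later treated families with more parameters. Each of the last three results loses a factor $\delta^{-\epsilon}$.

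The known examples force much less. Kolasa and Wolff built a BRK set whose $\delta$--neighborhood has area $O\big((\log\log\frac1\delta)^2(\log\frac1\delta)^{-2}\big)$. The double logarithm was removed by Yang and Zhong \cite{YZ} for parabolas, and by Chen, Yang and Zhong for circles (see \cite[\S1.1]{CY}). Yang and Zhong asked whether the $\epsilon$--losses in the $L^p\to L^q$ bounds can be replaced by logarithms or constants. For spheres in $\RR^n$, $n\geq3$, an $L^2$ argument is available, and the sharp bounds were recently completed by Chen and Yang \cite{CY}. They point out that in the plane, no lower bound better than $c_\epsilon\delta^\epsilon$ seems to be known for the area of the neighborhood of a BRK set.

\subsection{New results}
Our main theorem closes the gap between the upper and lower bounds.

\begin{thm}\label{mainThm}
Let $\Phi\in C^3$ satisfy \eqref{cinematic}, and let $U_1,U_2$ be sufficiently small. Then for all small $\delta>0$,
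\[
\norm{M^\delta_\Phi}_{L^3(\RR^2)\to L^3(\RR)}\sim(\log 1/\delta)^{2/3}.
\]
More generally, for $1\leq p,q\leq\infty$,
\begin{equation}\label{allpq}
\norm{M^\delta_\Phi}_{L^p\to L^q}\sim
\begin{cases}
(\log1/\delta)^{2/p}&\text{if }p\geq\max(3,q),\\[2pt]
\delta^{-\max\left(\frac3{2p}-\frac12,\ \frac1p-\frac1q\right)}&\text{otherwise.}
\end{cases}
\end{equation}
The implicit constants do not depend on $\delta$.
\end{thm}

\begin{cor}\label{circleCor}
Formula \eqref{allpq} holds for $M^\delta\colon L^p(\RR^2)\to L^q([1/2,1])$. The $\delta$--neighborhood of every BRK set has area $\gtrsim(\log1/\delta)^{-2}$.
\end{cor}

The upper bounds come from an inequality for arbitrary measures on families of $C^2$ curves. Write $\norm h=\sum_{k\leq2}\sup_{[0,1]}|h^{(k)}|$, and let $B(f,\rho)$ be the closed ball in this norm. Following \cite{PYZ}, we call $\mathcal F\subset C^2([0,1])$ \emph{cinematic}, with constant $K\geq1$, if $\diam\mathcal F\leq K$ and each difference $h$ of two members of $\mathcal F$ satisfies
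\begin{equation}\label{jet}
\norm h\leq K\big(|h(t)|+|h'(t)|+|h''(t)|\big),\qquad 0\leq t\leq1.
\end{equation}
For a finite Borel measure $\nu$ on $\mathcal F$ and $(t,y)\in[0,1]\times\RR$, define
\begin{gather*}
P_\delta\nu(t,y)=\delta^{-1}\nu\{f\colon|f(t)-y|\leq\delta\},\\
W_\gamma^\delta(\nu)=\sum_{\rho\geq\delta\text{ dyadic}}\rho^{-1/2}\int\nu(B(f,\rho))^{\gamma-1}d\nu(f).
\end{gather*}
The quantity $W^\delta_\gamma$ is a truncated form of the nonlinear energy of Hedberg and Wolff \cite{HW}.

\begin{thm}\label{energyThm}
If $\mathcal F$ is cinematic, $\delta>0$, and $\frac32\leq\gamma\leq\frac32+10^{-7}$, then
\[
\int(P_\delta\nu)^\gamma\leq C_K\,\delta^{3/2-\gamma}\,W^\delta_\gamma(\nu).
\]
\end{thm}

\begin{rem}
If $F\subset\mathcal F$ has at most $\rho/\delta$ elements in each ball of radius $\rho\geq\delta$, then for $\delta\leq1/2$ Theorem \ref{energyThm} gives $\norm{\sum_{f\in F}\chi_{f}}_{3/2}\lesssim(\delta\,\#F\,\log1/\delta)^{2/3}$, where $\chi_f$ is the indicator of $\{|y-f(t)|\leq\delta\}$. In \cite{PYZ} this is proved with $\delta^{-\epsilon}$ in place of the logarithm. We do not use \eqref{wolff} or any earlier tangency bound.
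\end{rem}

\subsection{Proof sketch}
A Whitney decomposition, in the spirit of \cite{TVV,Schlag}, reduces Theorem \ref{energyThm} to a bilinear estimate for two families $F,G$ whose curvatures are separated. The sum over Whitney scales already produces the logarithm in Theorem \ref{mainThm}, so the bilinear estimate must lose nothing. As in \cite{PYZ}, we sort pairs of curves by their angle $\theta$ of intersection, and use an $L^2$ bound inside each $\theta\times\theta^2$ rectangle. What remains is a weighted version of Wolff's problem \cite{Wolff2} of counting tangency rectangles. It has to be summed over all angles $\theta$, and over all values $\mu$ of the mass of the curves tangent to a rectangle.

We count rectangles by attaching signs to the four-cycles of tangencies between $F$ and $G$. The signed total is a sum of squares, and nondegenerate cycles contribute zero to it. Sums of squares of this kind go back to Pinchasi and Radoi\v ci\'c \cite{PR}, Marcus and Tardos \cite{MT}, and Janzer, Janzer, Methuku and Tardos \cite{JJMT}; the theorem of \cite{MT} was first applied to maximal functions in \cite{PYZ}. Our version allows weights, and it improves when the curves in each rectangle are far from parallel. A broad/narrow dichotomy (compare \cite{BG}) at an intermediate angle turns this improvement into a gain of $\mu^c$. The gain pays for the sum over $\mu$.

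To sum over $\theta$, we follow each curve through the angles. The mass tangent to it at a fixed point is monotone in $\theta$, so it is nearly constant except at $O(\log^2 1/\mu)$ dyadic angles. Where it is nearly constant, the curve belongs to a bundle that is tangent at a much finer scale, and any other curve can touch that bundle in only $O(1)$ rectangles. Thus each curve is charged for a number of angles that does not depend on $\delta$.

The lower bounds are proved in Appendix \ref{examples}.

\section{Proof of Theorem \ref{mainThm}}
\subsection{Initial reductions}\label{initial}
We first deduce the upper bounds in Theorem \ref{mainThm} from Theorem \ref{energyThm}. Rotate so that $e=(1,0)$. For $v=(x,r)$ near $v_0=(a,\Phi(a,b))$, the set $\{\Phi(x,\cdot)=r\}$ is, near $b$, a graph $y_2=u(v;y_1)$ with $u\in C^3$. Let subscripts on $\Phi$ denote $y$--derivatives. Then $u_t=-\Phi_1/\Phi_2$, and $u_{tt}+\Phi_{11}/\Phi_2$ is a $C^1$ multiple of $\Phi_1$. Since $\Phi_1(a,b)=0$, the second condition in \eqref{cinematic} says that $\nabla_x\Phi_1$ and $\nabla_x(\Phi_{11}/\Phi_2)$ are independent at $(a,b)$. Using $(x,u(v;b_1))$ as coordinates, we see that $v\mapsto(u,u_t,u_{tt})(v;b_1)$ has invertible derivative at $v_0$. Hence there are a ball $V$ about $v_0$ and an interval $I_0$ about $b_1$ with
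\[
\sum_{k\leq2}|\partial_t^ku(v;t)-\partial_t^ku(\tilde v;t)|\sim|v-\tilde v|,\qquad v,\tilde v\in V,\ t\in I_0.
\]
After an affine change of $t$, the functions $u(v;\cdot)$ form a cinematic family (compare the appendix of \cite{PYZ}). Take $U_1,U_2$ so small that every nonempty $\Gamma(x,r)$ has $(x,r)\in V$ and lies over the middle half of $I_0$.

Linearize $M^\delta_\Phi$ by a measurable choice of centers $x(r)$. Let $\gamma=p'$ be as in Theorem \ref{energyThm}, and let $q=2\gamma$. Let $\omega\geq0$ be a function on the bounded set of relevant radii with $\norm\omega_{q'}=1$, and let $\nu$ be the image of $\omega\,dr$ under $r\mapsto f_r=u(x(r),r;\cdot)$. By duality it is enough to bound $\norm{P_{C\delta}\nu}_\gamma$. If $\omega^*$ is the Hardy--Littlewood maximal function of $\omega$, then
\[
\rho^{-1/2}\nu(B(f_r,\rho))^{\gamma-1}\lesssim\min\big(\rho^{\gamma-3/2}\omega^*(r)^{\gamma-1},\ \rho^{-1/q}\big).
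\]
For $\gamma=3/2$ this gives $W^\delta_\gamma(\nu)\lesssim1+(\log1/\delta)\int\omega(\omega^*)^{1/2}\lesssim\log1/\delta$, which is the $L^3$ bound. For $\gamma>3/2$ the sum over $\rho$ is dominated by $\rho\sim\omega^*(r)^{-q'}$, so $W^\delta_\gamma(\nu)\lesssim\int\omega(\omega^*)^{q'-1}\lesssim1$. This is the upper bound in \eqref{allpq} when $q=2p'$ and $p$ is slightly less than 3. Interpolation with the trivial $L^1\to L^\infty$ bound extends it to $q=2p'$, $1\leq p<3$. All other cases follow from interpolation with $L^\infty\to L^\infty$ and H\"older's inequality in $r$.

To obtain Corollary \ref{circleCor}, note that $\Phi(x,y)=|x-y|$ satisfies \eqref{cinematic} off the diagonal. By compactness, Theorem \ref{mainThm} handles centers in a unit square. When $q\geq p$ we may sum over squares, and when $q<p$ we use H\"older's inequality. The area bound follows by applying the $L^3$ estimate to the indicator of the neighborhood.

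\subsection{Reduction to a bipartite estimate}
From now on, implicit constants depend only on $K$. We write $|\nu|$ for total mass, and we fix
\[
\sigma=1-10^{-6},\qquad\psi(\alpha,\beta)=\frac{\alpha\beta}{(\alpha+\beta)^{1/2}}\sim\min(\alpha^{1/2}\beta,\alpha\beta^{1/2}),\qquad\psi(0,0)=0.
\]
We will often use the inequality
\begin{equation}\label{scaling}
\psi(\alpha,\beta)\leq\kappa^{-1}\psi(\kappa\alpha,\beta),\qquad0<\kappa\leq1.
\end{equation}

It suffices to estimate the integral in Theorem \ref{energyThm} over $J\times\RR$, where $J\subset[0,1]$ is a closed interval of length $1/(8K)$. If $h$ satisfies \eqref{jet}, then
\begin{equation}\label{type}
|h^{(k)}|\geq\norm h/(8K)\ \text{ throughout $J$,\quad for some }k\in\{0,1,2\}.
\end{equation}
Indeed, if $|h|$ or $|h'|$ reaches $\norm h/(4K)$ on $J$ we may take $k=0$ or $1$, and otherwise \eqref{jet} allows $k=2$. We say that $h$ has \emph{type} $k$. In each case $h$ changes sign at most twice on $J$.

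\begin{defn}
A \emph{bipartite pair} consists of finite sets $F,G\subset C^2([0,1])$ such that $F\cup G$ satisfies \eqref{jet}, $\diam(F\cup G)\leq30K$, and $f''-g''\geq1$ on $J$ for all $f\in F$, $g\in G$. For a measure $\nu$ on $F\cup G$ we put
\[
\EE(\nu)=\int_{J\times\RR}\psi\big(P_\delta(\nu|_F),P_\delta(\nu|_G)\big).
\]
\end{defn}

Replacing every function by its negative interchanges the roles of $F$ and $G$. Theorem \ref{energyThm} will follow from part (b) of the next lemma. The easier part (a) is needed to prove (b).

\begin{lem}\label{bipartiteLem}
Let $\nu$ be a measure on a bipartite pair and let $0<\delta\leq1$. Then
\begin{enumerate}[label=(\alph*)]
\item $\EE(\nu)\lesssim\log^3(2/\delta)\,|\nu|^{3/2}$;
\item $\EE(\nu)\lesssim\int H^{1/2}d\nu$, where $H(f)=\sup_{\rho\geq\delta}\rho^{-\sigma}\nu(B(f,\rho))$.
\end{enumerate}
\end{lem}

\begin{lem}\label{whitneyLem}
Lemma \ref{bipartiteLem}(b) implies Theorem \ref{energyThm}. Lemma \ref{bipartiteLem}(a) implies that for measures on a cinematic family,
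\begin{equation}\label{weak}
\int(P_\delta\nu)^{3/2}\lesssim\log^3(2+1/\delta)\,W^\delta_{3/2}(\nu).
\end{equation}
\end{lem}
\begin{proof}
By \eqref{jet}, the map $f\mapsto(f,f',f'')(0)$ is a bi-Lipschitz embedding of $\mathcal F$ in $\RR^3$. So for each $r$ we can partition $\mathcal F$ into \emph{$r$--cells} of diameter at most $r$, with $O(1)$ cells meeting any ball of radius $O(r)$. Moving the mass of each $\delta$--cell to one of its points and doubling $\delta$, we may assume that $\nu$ has finite support.

For each dyadic $d\geq100K\delta$, consider the pairs $(F,G)$ of $d/(100K)$--cells that contain functions $f_0,g_0$ with $d\leq\norm{f_0-g_0}<2d$. Each cell belongs to $O(1)$ pairs. Write $p_S=P_\delta(\nu|_S)$. Expanding $(P_\delta\nu)^2$ and dividing by $(P_\delta\nu)^{2-\gamma}$ gives
\begin{equation}\label{whitney}
(P_\delta\nu)^\gamma\lesssim\sum_{\delta\text{--cells }S}p_S^\gamma+\sum_d\sum_{(F,G)}(p_F+p_G)^{\gamma-3/2}\psi(p_F,p_G).
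\end{equation}
The first sum is acceptable, because $\int p_S^\gamma\lesssim\delta^{1-\gamma}\nu(S)^\gamma$.

Fix $(F,G)$, and put $n=\nu(F\cup G)$ and $\lambda=d/(10K)\geq10\delta$. If $f_0-g_0$ has type $k$, then on $J$ all the functions $(f-g)^{(k)}$, with $f\in F$ and $g\in G$, have the same sign and have size at least $\lambda$. Let $\mathcal I=\int_{J\times\RR}\psi(p_F,p_G)$. If $k=0$ then $\mathcal I=0$. If $k=1$ then $\int_{J\times\RR}p_Fp_G\lesssim n^2/d$, so $\mathcal I\leq\int_{J\times\RR}(p_Fp_G)^{1/2}p_G^{1/2}\lesssim d^{-1/2}n^{3/2}$. If $k=2$, then dividing all functions by $\lambda$ produces a bipartite pair (in some order), and $\mathcal I$ equals $\lambda^{-1/2}$ times its value of $\EE$ at thickness $\delta/\lambda$.

Thus (a) yields $\mathcal I\lesssim\log^3(2+1/\delta)d^{-1/2}\int_{F\cup G}\nu(B(f,4d))^{1/2}d\nu$, and \eqref{weak} follows. Similarly, (b) yields $\mathcal I\lesssim d^{-1/2}\int_{F\cup G}H_d^{1/2}d\nu$, where $H_d(f)$ is the maximum of $(d/\rho)^\sigma\nu(B(f,\rho))$ over dyadic $\rho\in[\delta,4d]$. We have $p_F+p_G\leq n/\delta$, and $n\lesssim H_d$ on $F\cup G$. So the double sum in \eqref{whitney} has integral
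\[
\lesssim\delta^{3/2-\gamma}\sum_{\rho\geq\delta}\ \sum_{d\geq\rho/4}(d/\rho)^{\sigma(\gamma-1)-1/2}\rho^{-1/2}\int\nu(B(f,\rho))^{\gamma-1}d\nu.
\]
The sum over $d$ converges, since $\sigma(\gamma-1)<1/2$.
\end{proof}

The rest of this section is devoted to Lemma \ref{bipartiteLem}. We fix a bipartite pair, and refer to the elements of $F\cup G$ as curves.

\subsection{Properties of tangency rectangles}
For $t\in J$ define the pseudometric
\[
\Delta_t(f,g)=|f(t)-g(t)|^{1/2}+|f'(t)-g'(t)|,
\]
and let $B_t(f,\rho)$ denote its closed balls. There is a constant $C_0\geq1$ such that for any two curves and $t,t'\in J$,
\begin{align}
\Delta_{t'}(f,g)&\leq2\Delta_t(f,g)+C_0|t-t'|,\label{move}\\
\norm{f-g}\,|t-t'|&\lesssim\Delta_t(f,g)+\Delta_{t'}(f,g).\label{twoTimes}
\end{align}
The first inequality follows from Taylor's theorem. The second follows from the mean value theorem if $f-g$ has type 2; for the other types, $\norm{f-g}\lesssim\Delta_t(f,g)$.

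\begin{defn}
For each $\theta>0$ fix a maximal $\theta/C_0$--separated set of times in $J$. For each such time $t$, fix a maximal set of curves that is $\theta$--separated for $\Delta_t$. A \emph{$\theta$--rectangle} is a pair $R=(t_R,h_R)$ formed by one of these times and one of its curves. We say that $R$ contains $f$, and write $f\in R$, if $\Delta_{t_R}(f,h_R)\leq4\theta$. Put
\[
\alpha_R=\nu(F\cap R),\qquad\beta_R=\nu(G\cap R),\qquad m_R=\alpha_R+\beta_R.
\]
Rectangles with $m_R=0$ will be ignored.
\end{defn}

A $\Delta_t$--ball of radius $A\theta$, $A\geq1$, contains $O(A^3)$ curves that are $\theta$--separated. In particular, among the $\theta$--rectangles with times in an interval of length $\ell$, only $O(1+\ell/\theta)$ contain a given curve. If $\theta'\leq\theta/4$, then by \eqref{move} we can assign to each $\theta'$--rectangle $R'$ a \emph{parent}: a $\theta$--rectangle $R$ with $|t_R-t_{R'}|\leq\theta$ that contains every curve of $R'$. Each $\theta$--rectangle has $O((\theta/\theta')^4)$ children.

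\begin{lem}\label{orderLem}
Let $R_1,R_2$ be $\theta$--rectangles whose times satisfy $\ell=|t_1-t_2|\geq50\theta$. Suppose some $g\in G$ lies in both, and let $f_i\in F\cap R_i$. Then
\[
(f_1-f_2)(t_1)\leq-\ell^2/4,\qquad(f_1-f_2)(t_2)\geq\ell^2/4,\qquad\min_{t\in J}\Delta_t(f_1,f_2)\gtrsim\ell.
\]
The same holds with $F$ and $G$ interchanged and the two signs reversed.
\end{lem}
\begin{proof}
We have $(f_1-g)(t_1)\leq64\theta^2$ and $(f_2-g)(t_1)\geq\ell^2/2-8\theta\ell-64\theta^2$. This gives the first inequality, and the second is symmetric.

Let $h=f_1-f_2$ and $\eta=\Delta_{t_0}(f_1,f_2)$, where $t_0\in J$. Since $h$ changes sign, it does not have type 0. If it has type 1, then $\ell/2\leq\norm h\lesssim\eta$. If it has type 2, we may replace $h$ by $-h$ to make it convex. There is a point $t$ between $t_1$ and $t_2$ with $h(t)\leq0$ and $|h'(t)|\geq\ell/4$. With $x=|t-t_0|$, Taylor's theorem gives $\norm hx^2\lesssim\eta x+\eta^2$, whence $\norm hx\lesssim\eta$. Therefore $\ell/4\leq\eta+\norm hx\lesssim\eta$.
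\end{proof}

Two curves $f,\tilde f$ in a $\theta$--rectangle $R$ are \emph{$s$--parallel} in $R$ if
\[
\pi_R(f,\tilde f):=\norm{f-\tilde f}+\theta^{-1}|(f-\tilde f)'(t_R)|\leq s.
\]

\begin{lem}\label{parallelLem}
Let $0<s\leq1$. Two curves lie together in only $O(1/s)$ $\theta$--rectangles in which they are not $s$--parallel.
\end{lem}
\begin{proof}
Let $h$ be their difference. It suffices to cover the times of these rectangles by two intervals of length $O(\theta/s)$. If $\norm h>s/2$, use \eqref{twoTimes}. Otherwise $|h|\leq64\theta^2$ and $|h'|>s\theta/2$ at each of these times. If $h$ has type 1 or 2, the times lie in at most two intervals on which $|h'|\gtrsim s\theta$, and the claim follows. If $h$ has type 0, then $s\theta\lesssim\norm h\lesssim\theta^2$, so $J$ itself has length $O(\theta/s)$.
\end{proof}

For $(f,g)\in F\times G$, let $\theta(f,g)$ be the least dyadic $\theta\geq\sqrt\delta$ with $\min_{t\in J}\Delta_t(f,g)\leq\theta$. Note that $\theta(f,g)\lesssim1$. By \eqref{move} we can choose a $\theta(f,g)$--rectangle $R(f,g)$ that contains both curves. Given $F'\subset F$, $G'\subset G$ and a rectangle $R$, define
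\[
\EE_R(F',G')=\int_{J\times\RR}\frac{\Pi}{(P_\delta\nu)^{1/2}},\qquad\Pi=\delta^{-2}\sum_{\substack{(f,g)\in F'\times G'\\R(f,g)=R}}\nu(\{f\})\nu(\{g\})\chi_f\chi_g.
\]
Then $\EE(\nu)=\sum_R\EE_R(F,G)$, the sum being over rectangles of all dyadic scales $\sqrt\delta\leq\theta\lesssim1$.

\begin{lem}\label{localLem}
$\EE_R(F',G')\lesssim\psi\big(\nu(F'\cap R),\nu(G'\cap R)\big)$.
\end{lem}
\begin{proof}
Call the two masses $\alpha$ and $\beta$, and let $\theta$ be the scale of $R$. Suppose $R(f,g)=R$, and put $h=f-g$. Since $h''\geq1$, the set $\{t\in J\colon|h|\leq2\delta\}$ lies within $O(\theta)$ of $t_R$. Its length is $O(\delta/\theta)$. This is clear if $\theta<8\sqrt\delta$; otherwise the minimality of $\theta$ forces $|h'|\geq\theta/4$ on the set, and $h$ is convex. So over $J$, the function $\Pi$ has integral $O(\alpha\beta/\theta)$ and is supported in a vertical strip of width $O(\theta)$. Moreover $\Pi\leq P_\delta\nu\cdot P_\delta(\nu|_{G'\cap R})$. By Cauchy--Schwarz,
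\[
\EE_R(F',G')\leq\int_{J\times\RR}\Pi^{1/2}P_\delta(\nu|_{G'\cap R})^{1/2}\lesssim(\alpha\beta/\theta)^{1/2}(\beta\theta)^{1/2}=\alpha^{1/2}\beta.
\]
The bound $\alpha\beta^{1/2}$ is obtained in the same way.
\end{proof}

\subsection{Counting four-cycles}
\begin{lem}\label{cycleLem}
Let $T\geq2$, and let $\mathcal R$ be a set of $\theta$--rectangles with times in an interval of length $O(T\theta)$. Then
\begin{equation}\label{cycle1}
\sum_{R\in\mathcal R}\psi(\alpha_R,\beta_R)\lesssim(\log T)^2\big(\nu(F)\nu(G)|\nu|\big)^{1/2}.
\end{equation}
Suppose in addition that $0<s\leq1$, and that for each $R\in\mathcal R$ we have $m_R\leq m$ and are given $F_R\subset F\cap R$ and $G_R\subset G\cap R$. Assume that each curve of $F_R$ is $s$--parallel in $R$ to a part of $F_R$ of mass at most $\tau m_R$, and likewise for $G_R$. Then
\begin{equation}\label{cycle2}
\sum_{R\in\mathcal R}\frac{\nu(F_R)\nu(G_R)}{m_R^{1/2}}\lesssim(\log T)^2\big(\tau^{1/2}|\nu|^{3/2}+s^{-1/3}m^{1/6}|\nu|^{4/3}\big).
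\end{equation}
\end{lem}
\begin{proof}
For \eqref{cycle1}, set $F_R=F\cap R$ and $G_R=G\cap R$. Both left sides are then the same expression, which we call $\Sigma$. After splitting $\mathcal R$ into $O(1)$ classes, we may assume that distinct rectangles with a common curve have times at least $50\theta$ apart. As $f''-g''\geq1$, a pair $(f,g)\in F\times G$ now lies in at most one rectangle. If $(f,g)\in F_R\times G_R$ we call it an \emph{edge}, and give it the weight $a(f,g)=m_R^{-1/2}$; other pairs have weight 0. Number the $O(T)$ times in increasing order, and let $n(f,g)$ be the number of $t_R$.

All integrals and $L^2$ norms below are with respect to $\nu$ and its powers. For $\xi\in\RR$ put $a_\xi=ae^{i\xi n}$, and define three kernels on $F\times F$:
\begin{align*}
k_F(f_1,f_2)&=\int a(f_1,g)a(f_2,g)\,d\nu(g),\\
O_F(f_1,f_2)&=\sum_{R\colon f_1,f_2\in F_R}\nu(G_R)/m_R,\\
X^\xi_F(f_1,f_2)&=\int a_\xi(f_1,g)\overline{a_\xi(f_2,g)}\,\sgn\big(n(f_1,g)-n(f_2,g)\big)\,d\nu(g).
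\end{align*}
Thus $O_F$ is the part of $k_F$ in which the two edges have the same time. Define $k_G,O_G,X_G^\xi$ symmetrically. Expanding the squares shows that $\norm{k_F}_2=\norm{k_G}_2$. Call this number $N$, and let $D=\norm{O_F}_2+\norm{O_G}_2$. We claim that
\begin{equation}\label{ND}
N\lesssim(\log T)^2D.
\end{equation}

Consider a four-cycle, meaning a tuple $(f_1,f_2,g_1,g_2)$ for which each $(f_i,g_j)$ is an edge, with time $t_{ij}$ say. Its contribution to $\norm{X_F^\xi}_2^2+\norm{X_G^\xi}_2^2$ is $a_\xi(f_1,g_1)\overline{a_\xi(f_1,g_2)}\,\overline{a_\xi(f_2,g_1)}a_\xi(f_2,g_2)$ times
\[
S=\sgn(t_{11}-t_{21})\sgn(t_{12}-t_{22})+\sgn(t_{11}-t_{12})\sgn(t_{21}-t_{22}).
\]
Call the cycle degenerate if one of these four differences vanishes. If it is not degenerate, Lemma \ref{orderLem} shows that $f_1-f_2$ is negative at $t_{11},t_{12}$ and positive at $t_{21},t_{22}$. So the four times are distinct, and since $f_1-f_2$ changes sign at most twice, $\{t_{11},t_{12}\}$ does not interlace with $\{t_{21},t_{22}\}$. Using $g_1-g_2$, we see likewise that $\{t_{11},t_{21}\}$ does not interlace with $\{t_{12},t_{22}\}$. One of the three ways of pairing four distinct numbers is interlacing, so $\{t_{11},t_{22}\}$ interlaces with $\{t_{12},t_{21}\}$. This means that
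\[
(t_{11}-t_{21})(t_{12}-t_{22})(t_{11}-t_{12})(t_{21}-t_{22})<0,
\]
and hence $S=0$.

The cycles with $t_{11}=t_{21}$ have total weight $\iint O_Fk_F\leq DN$, and the other three kinds of degenerate cycle are similar. Therefore $\norm{X_F^\xi}_2^2\lesssim DN$ for all $\xi$. Now let $\mathcal D(\xi)=\frac1{2\pi}\sum_{|j|\leq CT}\sgn(j)e^{-ij\xi}$ be the conjugate Dirichlet kernel, whose $L^1$ norm is $O(\log T)$. We have $k_F-O_F=\int_0^{2\pi}\mathcal D(\xi)X_F^\xi\,d\xi$. It follows that $N\leq D+C(DN)^{1/2}\log T$, which gives \eqref{ND}.

Let $\deg f=\int a(f,g)d\nu(g)$, define $\deg g$ similarly, and put $U=\int_{F\cup G}\deg^2d\nu$. Since $\int_G\deg^2d\nu=\iint k_F$, and symmetrically for $F$, Cauchy--Schwarz and \eqref{ND} give
\begin{equation}\label{SU}
\Sigma^2\leq|\nu|U,\qquad U\leq2|\nu|N\lesssim(\log T)^2|\nu|D.
\end{equation}
By Minkowski's inequality,
\begin{equation}\label{mink}
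\norm{O_F(f,\cdot)}_2\leq\sum_{R\colon f\in F_R}\frac{\nu(G_R)\nu(F_R)^{1/2}}{m_R}\leq\deg f.
\end{equation}
So $D\lesssim U^{1/2}$, and \eqref{SU} yields $\Sigma\lesssim(\log T)^2|\nu|^{3/2}$. If, say, $\nu(F)\geq\nu(G)>0$, apply this after multiplying $\nu|_F$ by $\nu(G)/\nu(F)$. In view of \eqref{scaling} we obtain \eqref{cycle1}.

For \eqref{cycle2}, write $O_F=O'+O''$, where $O'$ collects the terms for which $f_1,f_2$ are $s$--parallel in $R$. As in \eqref{mink}, $\norm{O'(f,\cdot)}_2\leq\tau^{1/2}\deg f$. Lemma \ref{parallelLem} gives $O''\lesssim1/s$, while $\iint O''\leq\sum_R\nu(F_R)\nu(G_R)\leq m^{1/2}\Sigma$. Treating $O_G$ in the same way, we find
\[
D\lesssim(\tau U)^{1/2}+(s^{-1}m^{1/2}\Sigma)^{1/2}.
\]
Insert this in \eqref{SU}. If the first term is the larger, then $\Sigma\lesssim(\log T)^2\tau^{1/2}|\nu|^{3/2}$. Otherwise $\Sigma^{3/2}\lesssim(\log T)^2|\nu|^2s^{-1/2}m^{1/4}$.
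\end{proof}

Lemma \ref{bipartiteLem}(a) follows from Lemma \ref{localLem} and \eqref{cycle1}, applied with $T=2/\delta$ at each of $O(\log(2/\delta))$ scales. In particular, \eqref{weak} is now available for every cinematic family.

\subsection{A power saving at a single scale}
\begin{defn}
The measure $\nu$ is \emph{Frostman} if $\nu(S)\leq\max(\diam S,\delta)^\sigma$ for all $S\subset F\cup G$.
\end{defn}
This property passes to smaller measures, and it implies $|\nu|\lesssim1$. We begin with a localized form of \eqref{weak}.

\begin{lem}\label{linearLem}
Let $\nu$ be Frostman, $\theta\geq\sqrt\delta$ and $T\geq2$. If $\mathcal R$ is a set of $\theta$--rectangles with times in an interval of length $O(T\theta)$, then
\[
\sum_{R\in\mathcal R}m_R^{3/2}\lesssim T^{1-\sigma}(\log T)^3|\nu|.
\]
\end{lem}
\begin{proof}
Let $I=[t_0,t_0+\ell]\subset J$ be the interval. If $\ell<4\theta$, then each curve lies in $O(1)$ of the rectangles and the bound is trivial. Otherwise, give each $R$ a parent $Q$ at scale $\ell$. These parents satisfy $\sum m_Q\lesssim|\nu|$, so we may fix $Q$ and prove the bound for its children, with $m_Q$ in place of $|\nu|$.

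Put $\eta=2(8+C_0)^2\theta^2$. By \eqref{move}, $P_\eta(\nu|_R)=m_R/\eta$ at the points with $t\in I$, $|t-t_R|\leq\theta$ and $|y-h_R(t)|\leq\eta/2$. These form a set of area $\gtrsim\theta^3$. Also $\sum_{|t_R-t|\leq\theta}P_\eta(\nu|_R)\lesssim P_\eta(\nu|_Q)$ at each point $(t,y)$. Hence
\[
\sum_Rm_R^{3/2}\lesssim\int_{I\times\RR}P_\eta(\nu|_Q)^{3/2}.
\]
Replace each $f\in Q$ by $x\mapsto\ell^{-2}f(t_0+\ell x)$, and $\eta$ by $\delta'=\eta/\ell^2$. The integral is unchanged, $\delta'\geq\delta$, and $\delta'\gtrsim T^{-2}$. If a difference $h$ becomes $\tilde h$, then \eqref{jet} gives $\sup|\tilde h''|\leq\norm h\leq K\sum_{k\leq2}|\tilde h^{(k)}(x)|$ for all $x\in[0,1]$. It follows that the new family, which has diameter $O(1)$, is cinematic with constant $O(1)$. It also follows that its balls of radius $\rho\geq\delta'$ have mass $O(\min(\rho^\sigma,1))$. Its energy $W^{\delta'}_{3/2}$ is therefore $O(T^{1-\sigma}m_Q)$, and \eqref{weak} finishes the proof.
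\end{proof}

\begin{lem}\label{gainLem}
Let $\nu$ be Frostman, let $\theta\geq\sqrt\delta$, let $\mu>0$ be sufficiently small, and put $T=\mu^{-14}$. Let $\mathcal R$ be a set of $\theta$--rectangles with $m_R\leq\mu$ and with times in an interval of length $T\theta$. Then
\[
\sum_{R\in\mathcal R}\psi(\alpha_R,\beta_R)\lesssim\mu^c|\nu|,\qquad c=10^{-5}.
\]
\end{lem}
\begin{proof}
Put $s=\mu^{1/8}$, $n=112$, $\tau=s^{1/(4n)}$, and $\theta_j=s^jT\theta$, so that $\theta_n=\theta$. Give each $\theta_{j+1}$--rectangle a parent at scale $\theta_j$. Each $R\in\mathcal R$ then has ancestors $Q_0,\ldots,Q_n=R$, with masses $m_0\geq\dots\geq m_n$. Let $\mathcal Q_j$ be the set of all ancestors at scale $\theta_j$. By Lemma \ref{linearLem},
\begin{equation}\label{Lambda}
\sum_{Q\in\mathcal Q_j}m_Q^{3/2}\lesssim\Lambda|\nu|,\qquad\Lambda=T^{1-\sigma}(\log T)^3.
\end{equation}
Suppose $\mathcal Q\subset\mathcal Q_j$, and that $F_Q\subset F\cap Q$ and $G_Q\subset G\cap Q$ are given for $Q\in\mathcal Q$. Let $\mathcal R'$ consist of rectangles of $\mathcal R$ that descend from some $Q\in\mathcal Q$ and have all their curves in $F_Q\cup G_Q$. Apply \eqref{cycle1} to each measure $\nu|_{F_Q\cup G_Q}$, and then use Cauchy--Schwarz and \eqref{Lambda}. This gives
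\begin{equation}\label{descend}
\sum_{R\in\mathcal R'}\psi(\alpha_R,\beta_R)\lesssim(\log T)^2\big(\Lambda|\nu|\,\Sigma\big)^{1/2},\qquad\Sigma=\sum_{Q\in\mathcal Q}\frac{\nu(F_Q)\nu(G_Q)}{m_Q^{1/2}}.
\end{equation}
So it is enough to find a saving in $\Sigma$ at one level. Unless we say otherwise, $F_Q=F\cap Q$ and $G_Q=G\cap Q$.

Every $R\in\mathcal R$ satisfies at least one of the following.
\begin{enumerate}[label=(\roman*)]
\item $m_0\leq s^4$.
\item $m_{j+1}\leq s^3m_j$ for some $j$.
\item $m_j\leq s^4$ and $m_{j+1}\leq\tau^4m_j$ for some $j$.
\end{enumerate}
Indeed, $m_n\leq s^8$. If (i) and (ii) fail, then the first $m_i$ that is at most $s^4$ exceeds $s^7$. If (iii) also fails, then $m_n>\tau^{4n}s^7=s^8$, a contradiction. We treat each case, and each $j$, separately.

In case (i), use the ancestors at level 0. Each curve lies in $O(1)$ of them, so $\Sigma\leq\sum m_Q^{3/2}\lesssim s^2|\nu|$. In case (ii), use level $j+1$. Each rectangle has $O(s^{-4})$ children, so $\Sigma\lesssim s^{-4}s^{9/2}\Lambda|\nu|$ by \eqref{Lambda}.

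In case (iii), call $f\in F\cap Q_j$ \emph{heavy} in $Q_j$ if the curves of $F\cap Q_j$ that are $s$--parallel to it have mass greater than $\tau m_j$, and likewise for $G$. First consider those $R$ for which $Q_{j+1}$ contains no curve that is heavy in $Q_j$. For these we use level $j$, with $F_Q,G_Q$ the curves that are not heavy. By \eqref{cycle2} with $m=s^4$,
\[
\Sigma\lesssim(\log T)^2(\tau^{1/2}+s^{1/3})|\nu|.
\]

For the remaining $R$ we use level $j+1$. By symmetry we may assume that $Q_{j+1}$ contains a curve of $F$ that is heavy in $Q=Q_j$. A maximal set of such heavy curves at mutual $\pi_Q$--distance greater than $2s$ has at most $1/\tau$ elements. So the heavy curves fall into at most $1/\tau$ classes of $\pi_Q$--diameter at most $4s$. Suppose two children of $Q$, with times $t_1,t_2$, contain the same $g\in G$, and contain curves $f_1,f_2$ respectively from the same class. Then $|(f_1-f_2)'(t_2)|\leq8\theta_{j+1}$, and so
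\[
|t_1-t_2|\leq|(f_1-g)'(t_1)-(f_1-g)'(t_2)|\leq24\theta_{j+1}.
\]
Each $g$ therefore lies in $O(1/\tau)$ of the children $Q'$ under consideration. Since these have $m_{Q'}\leq\tau^4m_Q$,
\[
\sum_{Q'}\psi(\alpha_{Q'},\beta_{Q'})\leq\sum_{Q'}\beta_{Q'}m_{Q'}^{1/2}\lesssim\tau m_Q^{3/2}.
\]
Summing over $Q$ gives $\Sigma\lesssim\tau\Lambda|\nu|$.

In all cases $\Sigma\lesssim\tau^{1/2}\Lambda|\nu|$. By \eqref{descend}, the sum in the lemma is $O(\tau^{1/4}T^{1-\sigma}(\log T)^5|\nu|)$. This suffices, since $\tau^{1/4}=\mu^{1/14336}$ and $T^{1-\sigma}=\mu^{-14\cdot10^{-6}}$.
\end{proof}

\subsection{Proof of Lemma \ref{bipartiteLem}(b)}
The main step is to show that
\begin{equation}\label{frostmanBound}
\EE(\nu)\lesssim|\nu|^{7/5}\qquad\text{if $\nu$ is Frostman.}
\end{equation}
Since $\EE$ is homogeneous of degree $3/2$, we may assume that $|\nu|\leq c_0$, where $c_0$ is small in terms of $K$. The letter $\mu$ will denote a dyadic number with $\mu\leq2|\nu|$, and $T=\mu^{-14}$. The Frostman condition gives
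\begin{equation}\label{spread}
\nu(B(h,\mu^3))<\mu/4\qquad\text{for every curve $h$, provided that }\delta\leq\mu^3.
\end{equation}

\begin{defn}
Let $f$ be a curve, let $t\in J$, and let $\theta\geq\sqrt\delta$ be dyadic. The triple $(f,t,\theta)$ is \emph{$\mu$--rich} if $\nu(B_t(f,8\theta))\geq\mu/2$. The curve $f$ is \emph{$\mu$--exceptional} if there are $\mu$--rich triples $(f,t,\theta)$ and $(f,t',\theta)$ with $|t-t'|\geq T\theta$.
\end{defn}

\begin{lem}\label{exceptionalLem}
If $\nu$ is Frostman and $|\nu|\leq c_0$, then the set $Z_\mu$ of $\mu$--exceptional curves has mass at most $\mu/8$. It is empty unless $\delta\leq T^{-2}$.
\end{lem}
\begin{proof}
The second assertion holds because $T\sqrt\delta\leq|t-t'|\leq1$. For each $f\in Z_\mu$ fix $t,t',\theta$ as in the definition. Say that $(h_1,h_2,h_3,h_4)$ is a \emph{witness} for $f$ if
\[
h_1,h_2\in B_t(f,8\theta),\quad h_3,h_4\in B_{t'}(f,8\theta),\quad\norm{h_1-h_2}>\mu^3,\quad\norm{h_3-h_4}>\mu^3.
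\]
By \eqref{spread}, the witnesses for $f$ have $\nu^4$--measure $\gtrsim\mu^4$.

Suppose that $f$ and $\tilde f$ share a witness, where $\tilde f$ has data $\tilde t,\tilde t',\tilde\theta$ and $\tilde\theta\leq\theta$. Applying \eqref{twoTimes} to $h_1,h_2$ gives $|t-\tilde t|\lesssim\mu^{-3}\theta$. Then \eqref{move} gives $\Delta_t(\tilde f,h_1)\lesssim\mu^{-3}\theta$, and hence $\Delta_t(f,\tilde f)\lesssim\mu^{-3}\theta$. The same holds at $t'$. By \eqref{twoTimes} again, $\norm{f-\tilde f}\lesssim\mu^{-3}/T=\mu^{11}$. So the curves with a given witness have mass $O(\mu^{11\sigma})$. By Fubini's theorem, $\nu(Z_\mu)\lesssim\mu^{11\sigma-4}\leq\mu^2$.
\end{proof}

\begin{lem}\label{regularLem}
If $\nu$ is Frostman, $|\nu|\leq c_0$, and no curve is $\mu$--exceptional for any $\mu$, then $\EE(\nu)\lesssim|\nu|^{7/5}$.
\end{lem}
\begin{proof}
Fix $\mu$. For dyadic $\sqrt\delta\leq\theta\lesssim1$, let $\mathcal R_\theta$ be the set of $\theta$--rectangles with $\mu/2<m_R\leq\mu$. For each curve $f$, choose a $\mu$--rich triple $(f,t_f,\theta_f)$ with $\theta_f$ as small as possible. The triple $(f,t_f,\theta)$ is then rich for all $\theta\geq\theta_f$. Since $f$ is not exceptional,
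\begin{equation}\label{window}
f\in R\in\mathcal R_\theta\quad\Longrightarrow\quad\theta\geq\theta_f\ \text{ and }\ |t_R-t_f|<T\theta.
\end{equation}
Call $f$ \emph{stable} at scale $\theta$ if
\[
\theta\geq8T\theta_f\qquad\text{and}\qquad\nu\big(B_{t_f}(f,\theta/T)\big)\geq\tfrac34\nu\big(B_{t_f}(f,T^2\theta)\big).
\]
Let $A_\theta$ be the set of curves with $\theta_f\leq\theta$ that are not stable at scale $\theta$. The function $x\mapsto\nu(B_{t_f}(f,x))$ is nondecreasing, and lies in $[\mu/2,1]$ for $x\geq8\theta_f$. The intervals $[\theta/T,T^2\theta]$ have overlap $O(\log T)$. Hence each curve belongs to $O(\log^2T)$ of the sets $A_\theta$, and
\begin{equation}\label{fewScales}
\sum_\theta\nu(A_\theta)\lesssim(\log T)^2|\nu|.
\end{equation}

\emph{Claim.} If $R_1,R_2\in\mathcal R_\theta$ have a curve in common, and $f_i\in R_i$ are stable at scale $\theta$, then $\min_t\Delta_t(f_1,f_2)\leq\theta/2$.

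To see this, write $t_i=t_{f_i}$ and $D_i=B_{t_i}(f_i,\theta/T)$. By \eqref{window}, the times $t_1,t_2,t_{R_1},t_{R_2}$ are within $4T\theta$ of one another. Since $T$ is large, \eqref{move} shows that $D_1\cup D_2\subset B_{t_i}(f_i,T^2\theta)$ for $i=1,2$. Stability now gives
\[
\nu(D_1\cap D_2)\geq\tfrac12\nu(D_1\cup D_2)\geq\mu/4.
\]
We have $8T\sqrt\delta\leq\theta\lesssim1$, so \eqref{spread} applies, and $D_1\cap D_2$ contains two curves at distance greater than $\mu^3$. By \eqref{twoTimes}, $|t_1-t_2|\lesssim\mu^{-3}\theta/T$. Then \eqref{move} gives $\Delta_{t_1}(f_1,f_2)\lesssim\mu^{11}\theta$, which proves the claim.

We now split $\sum_{R\in\mathcal R_\theta}\EE_R(F,G)$ according to which curves of a pair $(f,g)$ with $R(f,g)=R$ are stable. By \eqref{window}, those that are not stable lie in $A_\theta$. They cannot both be stable: the claim, with $R_1=R_2=R$, would contradict the minimality of $\theta(f,g)$.

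Next consider pairs with $f$ stable and $g\in A_\theta$. By the claim and the last inequality of Lemma \ref{orderLem}, the rectangles of $\mathcal R_\theta$ that contain $g$ and a stable curve of $F$ have times within $O(\theta)$ of one another. So there are $O(1)$ of them. Since $\psi(\alpha,\beta)\leq\alpha^{1/2}\beta$, Lemma \ref{localLem} shows that these pairs contribute $O(\mu^{1/2}\nu(A_\theta))$. The same is true with $F$ and $G$ interchanged.

Finally, consider pairs with $f,g\in A_\theta$. Cover $J$ by disjoint intervals $I$ of length $T\theta$, and let $\nu_I$ be the restriction of $\nu$ to the curves $f\in A_\theta$ with $\operatorname{dist}(t_f,I)\leq T\theta$. Then $\sum_I|\nu_I|\lesssim\nu(A_\theta)$. By \eqref{window} and Lemma \ref{localLem}, the rectangles with $t_R\in I$ contribute
\[
\lesssim\sum_R\psi\big(\nu_I(F\cap R),\nu_I(G\cap R)\big)\lesssim\min\big((\log T)^2|\nu|^{1/2},\ \mu^c\big)|\nu_I|.
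\]
Here we applied \eqref{cycle1} and Lemma \ref{gainLem} to $\nu_I$. The minimum is at most $(\log T)^2|\nu|^{2/5}\mu^{c/5}$. Summing over $I$, then over $\theta$ by \eqref{fewScales}, and then over $\mu$, we obtain
\[
\EE(\nu)\lesssim|\nu|\sum_{\mu\leq2|\nu|}\big(\mu^{1/2}+|\nu|^{2/5}\mu^{c/5}\big)\log^4(1/\mu)\lesssim|\nu|^{7/5}.\qedhere
\]
\end{proof}

For sets of curves $X,Y$, let $\EE(X,Y)$ denote the value of $\EE$ for the restriction of $\nu$ to the bipartite pair $(F\cap X,G\cap Y)$. If products $X_i\times Y_i$ cover $F\times G$, then $\EE(\nu)\leq\sum_i\EE(X_i,Y_i)$, because restriction only decreases the denominator of $\psi$.

\begin{proof}[Proof of \eqref{frostmanBound}]
Let $X_\mu$ be the set of curves that are not $\mu'$--exceptional for any $\mu'<\mu$. Let $Y_\mu=X_\mu\cap Z_\mu$, and let $X$ be the set of curves that are never exceptional. Only finitely many $Z_\mu$ are nonempty, so
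\[
\EE(\nu)\leq\EE(X,X)+\sum_{\mu\leq2|\nu|}\big(\EE(X_\mu,Y_\mu)+\EE(Y_\mu,X_\mu)\big).
\]
Decreasing a measure cannot create exceptional curves, so Lemma \ref{regularLem} applies to $\EE(X,X)$. To bound $\EE(X_\mu,Y_\mu)$, multiply the measure on $F\cap X_\mu$ by $\kappa=\mu/(8|\nu|)$. By Lemma \ref{exceptionalLem}, the pair now has mass at most $\mu/4$, so it has no $\mu'$--rich triples with $\mu'\geq\mu$. By construction it has no $\mu'$--exceptional curves with $\mu'<\mu$. Lemma \ref{regularLem} and \eqref{scaling} give
\[
\EE(X_\mu,Y_\mu)\lesssim\kappa^{-1}\mu^{7/5}\lesssim|\nu|\mu^{2/5}.
\]
The same bound holds for $\EE(Y_\mu,X_\mu)$, and we sum over $\mu$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{bipartiteLem}(b)]
Now let $\nu$ be arbitrary, and put $W=\int H^{1/2}d\nu$. Since $H\gtrsim|\nu|$, we have $|\nu|^{3/2}\lesssim W$. Let $X_j=\{H\leq2^j\}$ and $Y_j=X_j\setminus X_{j-1}$. Then $\nu(Y_j)\lesssim2^{-j/2}W$, and $2^{-j}\nu|_{X_j}$ is Frostman. By \eqref{frostmanBound} and homogeneity, every measure $\nu'\leq\nu|_{X_j}$ satisfies $\EE(\nu')\lesssim2^{j/10}|\nu'|^{7/5}$. Using \eqref{scaling} with $\kappa=\nu(Y_j)/|\nu|$, we get
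\[
\EE(X_j,Y_j)+\EE(Y_j,X_j)\lesssim2^{j/10}|\nu|\,\nu(Y_j)^{2/5}\lesssim2^{-j/10}|\nu|\,W^{2/5}.
\]
Only indices with $2^j\gtrsim|\nu|$ occur. Hence $\EE(\nu)\lesssim|\nu|^{9/10}W^{2/5}\lesssim W$.
\end{proof}

By Lemma \ref{whitneyLem} and Section \ref{initial}, this establishes Theorem \ref{energyThm} and the upper bounds in Theorem \ref{mainThm}.

\begin{rem}
The cancellation in Lemma \ref{cycleLem} depends on two curves crossing at most twice. The argument does not address the $\delta^{-\epsilon}$ loss for the families with higher order tangencies studied in \cite{Zahl2}.
\end{rem}

\appendix
\section{Lower bounds}\label{examples}
The examples are those of \cite{KW,YZ}, adapted to a general defining function. We use the notation of Section \ref{initial}, and write $v_0=(a,r_0)$.

Let $z(t)=\nabla_vu(v_0;t)$. The vectors $z,z',z''$ are independent for $t$ near $b_1$. The vector $(0,0,1)$ cannot equal $A(t)z+B(t)z'$ on an interval, since differentiation would give $B=0$ and then $A=0$. So there is an interval $I_1$, as close to $b_1$ as we like, such that $v\mapsto(u(v;t),u_t(v;t),r)$ is a diffeomorphism near $v_0$, uniformly for $t\in I_1$. We may assume that for $v$ near $v_0$ the graph of $u(v;\cdot)$ over $I_1$ lies in $U_2$. For such $v$, for $t\in I_1$ and for small $\eta$, we can therefore increase the radius of $v$ by $\eta$ while keeping $u$ and $u_t$ fixed at $t$. The new parameter $\tilde v=\tilde v(v,t,\eta)$ satisfies
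\begin{equation}\label{slide}
|\tilde v-v|\lesssim|\eta|,\qquad|u(\tilde v;t')-u(v;t')|\lesssim|\eta|\,|t'-t|^2.
\end{equation}

If $w$ is the indicator of the $C\delta$--neighborhood of $\Gamma(a,r_0)$, then $M^\delta_\Phi w\gtrsim1$ for $|r-r_0|\leq\delta$. This gives the lower bound $\delta^{1/q-1/p}$. If we keep only the part of this neighborhood that lies over a subinterval of $I_1$ of length $\sqrt\delta$, then by \eqref{slide} we have $M^\delta_\Phi w\gtrsim\delta^{1/2}$ on a fixed interval of radii. This gives the lower bound $\delta^{1/2-3/(2p)}$.

For the logarithmic bound, let $n=\lceil\log_2(1/\delta)\rceil$, and let $t_1<\dots<t_n$ be equally spaced points that span $I_1$. Fix a small constant $\eta_0$, and define
\[
V_0=\{v_0\},\qquad V_j=V_{j-1}\cup\{\tilde v(v,t_j,2^{-j}\eta_0)\colon v\in V_{j-1}\}.
\]
The radii of the elements of $V_n$ are $\delta$--dense in $[r_0,r_0+\eta_0]$. Let $E$ be the union of the vertical $C\delta$--neighborhoods of their graphs over $[t_1,t_{\lfloor n/2\rfloor}]$. Then $M^\delta_\Phi\chi_E\gtrsim1$ on $[r_0,r_0+\eta_0]$.

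Suppose $t\in[t_k,t_{k+1}]$ with $k\leq n/2$. By \eqref{slide}, each value $u(v;t)$ with $v\in V_n$ lies within
\[
O\Big(\sum_{j>k}2^{-j}(j-k)^2n^{-2}\Big)=O(2^{-k}n^{-2})
\]
of one of the $2^k$ values coming from $V_k$. So the slice of $E$ above $t$ has length $O(n^{-2}+2^k\delta)=O(n^{-2})$. Hence $|E|\lesssim(\log1/\delta)^{-2}$, and $\norm{M^\delta_\Phi}_{L^p\to L^q}\gtrsim(\log1/\delta)^{2/p}$. This completes the proof of Theorem \ref{mainThm}.

\end{document}
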